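\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\st}{\mathsf{st}}
\DeclareMathOperator{\CHM}{CHM}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\jac}{jac}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

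\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rmk}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\begin{document}

\title{Mirror symmetry for Chow motives of dual Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the topological mirror symmetry of Hausel--Thaddeus comes from an isomorphism of Chow motives relative to the Hitchin base. More generally, two symplectic orbifolds with gerbes, whose Lagrangian fibrations are dual over the generic point of the base, have isomorphic stringy Chow motives over the whole base. For Calabi--Yau orbifolds generically fibred in dual abelian varieties we prove the same modulo homological equivalence. The correspondence is obtained by $p$-adic and motivic integration. It is invertible because homologically trivial relative correspondences on a Lagrangian fibration turn out to be nilpotent.
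\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth moduli space of Higgs bundles is a holomorphic symplectic variety, and its Hitchin map is a proper Lagrangian fibration. Hausel and Thaddeus \cite{HT} discovered that the smooth Hitchin fibres for $\SL_n$ and $\PGL_n$ are torsors under dual abelian varieties, and predicted that the two spaces have the same stringy Hodge numbers. Groechenig, Wyss and Ziegler \cite{GWZ1} proved this by comparing $p$-adic volumes. We show that their equality of numbers comes from an algebraic correspondence which lies over the Hitchin base and is invertible modulo rational equivalence. The same holds for any two dual Lagrangian fibrations.

Let $C$ be a smooth projective complex curve of genus at least $2$, let $d$ and $e$ be prime to $n$, and let $L$ be a line bundle of degree $d$. Write $\M^L_{\SL_n}$ for the variety of stable trace-free Higgs bundles of rank $n$ and determinant $L$. Write $\M^e_{\PGL_n}$ for the orbifold of stable $\PGL_n$-Higgs bundles of degree $e$, and $\alpha_L$ for its gerbe, as in \cite[Theorem 1.1]{GWZ1}. Both spaces are proper over the Hitchin base $\mathcal A$. The \emph{stringy motive} $h_\st$ is the sum of the motives of the twisted sectors, with the usual fermionic shifts and local systems (Definition \ref{def:stringy}).

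\begin{theorem}\label{thm:higgs}
In the category of Chow motives over $\mathcal A$ with coefficients in $\Q(\mu_n)$ there is an isomorphism
\[ h(\M^L_{\SL_n})\simeq h_\st(\M^e_{\PGL_n},\alpha_L). \]
\end{theorem}

The two sides therefore have the same Chow groups and higher Chow groups, the same Hodge structures and perverse filtrations, and the same motive over every point of $\mathcal A$.

Theorem \ref{thm:higgs} is an instance of a general statement. Let $B$ be a normal variety with function field $K$. A \emph{Calabi--Yau orbifold over $B$} is an orbifold $\X$ with a proper surjection to $B$, such that the canonical bundle of $\X$ is the pullback of a line bundle on $B$. It is a \emph{Lagrangian fibration} if $\X$ has a symplectic form for which the fibres are Lagrangian. For manifolds it suffices to check this on a general fibre \cite{Mat}.

\begin{definition}\label{def:dual}
Let $T_1,T_2$ be torsors under abelian varieties $A_1,A_2$ over a field, and let $\alpha_i\in\Br(T_i)$. We call $(T_1,\alpha_1)$ and $(T_2,\alpha_2)$ \emph{dual} if there is an $(\alpha_2-\alpha_1)$-twisted line bundle $\mathcal P$ on $T_1\times T_2$ such that $a\mapsto\mathcal P_{y+a}\otimes\mathcal P_y^{-1}$ is an isomorphism $A_2\to\Pic^0_{T_1}=A_1^\vee$. Here $y$ is any geometric point of $T_2$.
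\end{definition}

\begin{theorem}[Motivic Mirror Symmetry, cf.\ Theorem \ref{thm:mirror}]\label{thm:main}
Let $\X_1,\X_2$ be Calabi--Yau orbifolds over $B$, let $\alpha_i\in\Br(\X_i)[N]$, and use coefficients in $\Q(\mu_N)$. Assume that the generic fibres of $(\X_1,\alpha_1)$ and $(\X_2,\alpha_2)$ are dual.
\begin{itemize}
\item[(a)] The motives $h_\st(\X_1,\alpha_1)$ and $h_\st(\X_2,\alpha_2)$ over $B$ are isomorphic modulo homological equivalence.
\item[(b)] If $\X_1$ and $\X_2$ are Lagrangian fibrations, then these motives are isomorphic as Chow motives over $B$.
\end{itemize}
\end{theorem}

The abstract mirror theorem \cite[Theorem 6.11]{GWZ1} compares stringy $E$-polynomials. It assumes that the orbifolds are abelian global quotients, that outside codimension two they are torsors under group schemes, and that these group schemes are related by an isogeny over the whole base. None of this is needed here. Part (b) applies in particular to projective hyperk\"ahler manifolds, whose motives are not known to be finite-dimensional.

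The theorem fails with integral coefficients. The spaces $T^*A$ and $T^*A^\vee$ are dual Lagrangian fibrations, and their integral Hodge structures on $H^1$ differ unless $A\simeq A^\vee$. We do not prove (b) for arbitrary Calabi--Yau orbifolds. In relative dimension zero this would establish, for birational Calabi--Yau varieties over a common base, the conjecture that $K$-equivalence preserves Chow motives \cite{Wang}.

\subsubsection*{Strategy}
For (a) we follow the outline of \cite{GWZ1}, and of its motivic version by Loeser--Wyss \cite{LW}. The class of $h_\st$ is a motivic volume, which we compute fibre by fibre over the arcs of $B$. The volume of a fibre is the product of an isogeny invariant and an Artin motive, and Tate duality determines the Frobenius traces of the latter. The resulting equality of classes gives an isomorphism, because homological motives have the Krull--Schmidt property.

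Chow motives are not known to have this property. We pass from (a) to (b) by the following result, which is the main new ingredient.

\begin{theorem}[cf.\ Theorem \ref{thm:nil}]
Let $\X\to B$ be a Lagrangian fibration. An endomorphism of the relative Chow motive $h(\X)$ which acts by zero on the cohomology of every fibre is nilpotent.
\end{theorem}

Over a subvariety $Z\subset B$, composition of correspondences is governed by the intersection classes of the components of the fibres. These classes have relative dimension at most $\dim Z$, and they are equivariant for $\dim Z$ independent Hamiltonian vector fields. Modulo algebraic equivalence they are therefore carried by abelian varieties, where Kimura's nilpotence theorem applies. The dimension count is the one behind Ng\^o's support theorem \cite{Ngo}. Without vector fields it is the count used by de Cataldo--Migliorini \cite{dCM} for semismall maps.

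\subsubsection*{Previously known cases}
After \cite{GWZ1}, Loeser--Wyss \cite{LW} proved the equality of the two sides of Theorem \ref{thm:higgs}, pushed forward to a point, in a localised Grothendieck ring of Chow motives. Maulik--Shen \cite{MS} obtained an isomorphism of complexes of sheaves on $\mathcal A$. Hoskins--Pepin Lehalleur \cite{HPL} lifted it to an isomorphism of absolute motives, using that these motives are of abelian type. They state the expectation that a relative isomorphism over $\mathcal A$ exists. Theorem \ref{thm:higgs} provides one for Higgs fields with values in the canonical bundle.

For $\GL_n$, Maulik--Shen--Yin \cite{MSY} showed by Fourier transforms that the relative Chow motive does not depend on the coprime degree. Groechenig--Shen \cite{GS} proved mirror symmetry for topological $K$-theory. For other extensions of the $p$-adic method see \cite{GWZ2,GWZ3,Ang,GSu}.

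\subsubsection*{Conventions}
Varieties are quasi-projective over $\C$. Stacks are separated Deligne--Mumford stacks with quasi-projective coarse space. An \emph{orbifold} is a smooth connected stack with trivial generic stabiliser. We fix an integer $N$ killing the Brauer classes under consideration. Chow groups and motives have coefficients in $\Lambda=\Q(\mu_N)$.

\section{Stringy motives and gerbes}

\subsection{Relative motives}
Let $\CHM(B)$ be the category of Chow motives over $B$ of Corti--Hanamura \cite{CH}. Its objects are the summands of finite sums of objects $h(Y)\otimes\LL^a$, where $Y$ is smooth, $\pi\colon Y\to B$ is proper and $\LL$ is the Lefschetz motive. Morphisms are cycle classes on fibre products $Y\times_BY'$. The \emph{realisation} functor sends $h(Y)\otimes\LL^a$ to $R\pi_*\Lambda[-2a]$.

Since the coefficients are rational, $Y$ may be a smooth stack, with the intersection theory of \cite{Vis}. Then $h(Y)$ is the motive of the coarse space. It is a summand of $h(Y')$ for any smooth variety $Y'$ with a proper generically finite surjection to $Y$.

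We also use the triangulated categories $\DM_c$ of constructible motives \cite{CD}. They have the six operations and localisation triangles. Objects and morphisms over a generic point spread out to an open subset, and extension of the base field is conservative. By \cite{Bon,Jin}, the functor $h(Y)\mapsto\pi_*\Lambda$ embeds $\CHM(B)$ in $\DM_c(B)$ and identifies the split Grothendieck group of the former with $K_0(\DM_c(B))$.

A class $\xi\in H^1(Y,\Z/N)$ defines an Artin motive $\Lambda_\xi$ of rank one on $Y$. For any $f\colon Y\to B$ we put $h(Y,\xi)=f_!\Lambda_\xi$. If $Y$ is smooth and $f$ is proper, this is an isotypic summand of the Chow motive of the $\Z/N$-torsor $\xi$.

\subsection{Gerbes and transgression}
Let $\X$ be a Calabi--Yau orbifold over $B$, with inertia stack $I\X$, and let $r$ be a multiple of the orders of its stabilisers. Suppose that an automorphism $\gamma$ acts on the tangent space with eigenvalues $\exp(2\pi ic_j/r)$, where $0\le c_j<r$. Its \emph{fermionic shift} is $F(\gamma)=\sum c_j/r$. This is locally constant on $I\X$. It is an integer, because $\gamma$ acts trivially on the canonical bundle.

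Lift $\alpha\in\Br(\X)[N]$ to $H^2(\X,\Z/N)$ and pull it back along the tautological map
\[ I\X\times S^1\to I\X\times B\mu_r\to\X. \]
Integration over the circle gives the \emph{transgression} $\tau(\alpha)\in H^1(I\X,\Z/N)$; compare \cite[\S2.2]{GWZ1}. It does not depend on the lift, since the function by which $\gamma$ acts on a line bundle is locally constant on $I\X$.

\begin{definition}\label{def:stringy}
The \emph{stringy motive} of $(\X,\alpha)$ is
\[ h_\st(\X,\alpha)=\bigoplus_{Y\in\pi_0(I\X)}h(Y,\tau(\alpha))\otimes\LL^{F(Y)}\in\CHM(B). \]
\end{definition}

Reversing the circle replaces $\alpha$ by $-\alpha$. Our hypotheses are unchanged when both $\alpha_i$ change sign, so the orientation does not affect the theorems. We fix it in the proof of Theorem \ref{thm:orbifold}.

\subsection{From Grothendieck classes to homological motives}
The category of \emph{homological motives} over $B$ is the idempotent completion of the quotient of $\CHM(B)$ by the morphisms with zero realisation. Its morphism spaces are finite-dimensional, so it has the Krull--Schmidt property. Thus its split Grothendieck group $\KK(B)$ is free on the indecomposable objects, and objects with the same class are isomorphic.

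Let $[Y,\xi]\in\KK(B)$ be the image of the class of $h(Y,\xi)$ in $K_0(\DM_c(B))$. It is additive in $Y$. Let $\KK_{\le m}$ be spanned by the indecomposables whose realisation has no cohomology sheaves in degrees above $m$. Nonzero homological motives have nonzero realisation, so $\bigcap_m\KK_{\le m}=0$. Hence $\KK(B)$ embeds in its completion for $m\to-\infty$, on which $\LL^b-1$ acts invertibly for $b>0$. We have
\begin{equation}\label{eq:estimate}
\LL^{-a}[Y,\xi]\in\KK_{\le 2(\dim Y-a)}.
\end{equation}
To see this, compactify and resolve the torsor $\xi$ equivariantly, and use induction on the dimension. This writes $[Y,\xi]$ as a combination of summands of motives $h(Y')$ with $\dim Y'\le\dim Y$.

\section{Arithmetic of local fields}

Let $F$ be a non-archimedean local field of residue characteristic $p$. For a Brauer class $\alpha$ on an $F$-variety $T$ and $x\in T(F)$, put $f_\alpha(x)=\exp(2\pi i\inv\alpha(x))$. We identify top-degree forms on an abelian variety with those on its torsors. The following argument is that of \cite[Theorem 6.16]{GWZ1}.

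\begin{proposition}\label{prop:padic}
Let $(T_1,\alpha_1)$ and $(T_2,\alpha_2)$ be dual over $F$. Let $\phi\colon A_1\to A_2$ be an isogeny of degree prime to $p$, and let $\nu$ be a top-degree form on $A_2$. Then
\begin{equation}\label{eq:padic}
\int_{T_1(F)}f_{\alpha_1}|\phi^*\nu|=\int_{T_2(F)}f_{\alpha_2}|\nu|.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that both torsors have rational points. Restricting $\mathcal P$ to a point $(x_1,x_2)$ shows that $\alpha_1(x_1)=\alpha_2(x_2)$, so the two integrands are the same constant. The dual abelian varieties $A_1$ and $A_2$ have equal volumes for $|\phi^*\nu|$ and $|\nu|$ by \cite[\S2.1]{GWZ2}.

By symmetry it remains to treat the case $T_1(F)=\emptyset\neq T_2(F)$. For $y\in T_2(F)$ and $a\in A_2(F)$, the line bundle $\mathcal P_{y+a}\otimes\mathcal P_y^{-1}$ is twisted by $\alpha_2(y+a)-\alpha_2(y)$. This class is therefore the obstruction to representing $a\in\Pic^0_{T_1}(F)$ by a line bundle. Up to sign, the obstruction is the Tate pairing of $a$ with $[T_1]\in H^1(F,A_1)$, and this pairing is perfect \cite[I.3.4, I.3.5, III.7.8]{Mil}. So $f_{\alpha_2}$ is a multiple of a nontrivial character, and both integrals vanish.
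\end{proof}

\begin{definition}\label{def:arith}
Let $(\X_i,\alpha_i)$ be Calabi--Yau orbifolds over $B$ whose generic fibres $T_i$ are torsors under abelian varieties $A_i$. We call them \emph{arithmetically dual} if there is an isogeny $\phi\colon A_1\to A_2$ with the following property. After spreading out over a dense open $S\subset B$ and a finitely generated subring $R\subset\C$, equation \eqref{eq:padic} holds for the fibres over every $b\in S(k((t)))\cap B(k[[t]])$, for every homomorphism from $R$ to a finite field $k$.
\end{definition}

\begin{example}\label{ex:arith}
The following pairs are arithmetically dual.
\begin{itemize}
\item[(a)] Pairs with dual generic fibres. Take a polarisation for $\phi$, invert its degree in $R$, spread out $\mathcal P$ and apply Proposition \ref{prop:padic}.
\item[(b)] The dual pairs of abstract Hitchin systems of \cite{GWZ1}, by \S6.3 and Theorem 6.16 there.
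\item[(c)] Pairs with $\alpha_i=0$ and $A_1=A_2$, such that $T_1$ and $T_2$ generate the same subgroup of $H^1(K,A_1)$. Each torsor maps to the other, so their specialisations have rational points simultaneously.
\end{itemize}
\end{example}

\section{Motivic integration}

\subsection{Charts and volumes}\label{sec:charts}
For a scheme $\W$ over $\A^1=\operatorname{Spec}\C[t]$ we write $\W_0$ for the fibre over $t=0$. An \emph{arc} of $\W$ is a section over $\kappa[[t]]$, where $\kappa$ ranges over all field extensions of $\C$. Schemes over $\A^1$ are separated and of finite type.

If $\W$ is smooth over $\A^1$, cylinders of arcs have a motivic measure with values in $K_0(\mathrm{Var}/\W_0)[\LL^{-1}]$. We normalise it so that the total measure is $[\W_0]$. We need two standard facts \cite{CNS}.
\begin{itemize}
\item[(M1)] Let $g\colon\V\to\W$ be a morphism of smooth $\A^1$-schemes which is an open immersion over $t\ne0$. Assume that $\V_0$ is irreducible, and let $\jac(g)$ be the order of the Jacobian along $\V_0$. Then the arcs of $\V$ form a cylinder of measure $\LL^{-\jac(g)}[\V_0]$.
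\item[(M2)] Suppose that an increasing sequence of cylinders covers all arcs not contained in a given nowhere dense closed subset. Then their measures converge to $[\W_0]$ in the dimension filtration.
\end{itemize}

Let $V$ be a smooth variety over $B$. A \emph{point} of $V$ will mean an element of $V(\kappa((t)))$ whose image in $B$ lies in $B(\kappa[[t]])$.

\begin{definition}
A \emph{chart} of $V$ is a smooth $\A^1$-scheme $\V$ with irreducible special fibre, together with an open immersion $\V\setminus\V_0\hookrightarrow V\times\Gm$ over $\Gm$, such that the map to $B$ extends to $\V$. We regard its arcs as points of $V$. A set of points is \emph{bounded} if it has a finite partition into charts.
\end{definition}

Let $\W$ be any $\A^1$-scheme over $B$ such that $\W\setminus\W_0$ is open in $V\times\Gm$. Its arcs form a bounded set, with a partition into charts mapping to $\W$. Indeed, take a resolution which is an isomorphism over $t\neq0$. Every arc lifts uniquely and lands in the locus where $t$ is smooth. This has the following consequences.
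\begin{itemize}
\item Two partitions have a common refinement, and a partition can be refined so that its charts map to any given model of $V$ which is proper over $B$. One takes closures of diagonals and of graphs.
\item The arcs of a chart $\V$ which reduce into a proper closed subset of $\V_0$ have a partition into charts $g\colon\V'\to\V$ with $\jac(g)\ge1$. One blows up this subset.
\end{itemize}

Now suppose that the canonical bundle of $V$ is identified with the pullback of a line bundle on $B$, and let $\alpha\in\Br(V)[N]$. For a chart $\V$, a local generator of this line bundle defines a rational section of $\Omega^{\mathrm{top}}_{\V/\A^1}$. Let $a(\V)$ be its order along $\V_0$, and let $\partial\alpha\in H^1(\V_0,\Z/N)$ be the residue of $\alpha$. We put
\[ \vol(\V)=\LL^{-a(\V)}[\V_0,\partial\alpha]\in\KK(B). \]
For a morphism of charts $g\colon\V'\to\V$ we have $a(\V')=a(\V)+\jac(g)$, and residues are compatible with pullback. By (M1) and common refinement, $\vol$ extends additively to all bounded sets.

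\subsection{The orbifold formula}
The next theorem is a relative and twisted form of the motivic McKay correspondence \cite{DL,Yas}; see also \cite{LW}. We include a proof, using twisted arcs on a frame bundle, as is done $p$-adically for quotient stacks in \cite{GWZ3}.

\begin{theorem}\label{thm:orbifold}
Let $(\X,\alpha)$ be a Calabi--Yau orbifold over $B$, and let $V\subset\X$ be a dense open subscheme. If $\mathcal S_1\subset\mathcal S_2\subset\cdots$ are bounded sets which exhaust the points of $V$, then $\vol(\mathcal S_m)$ converges to $[h_\st(\X,\alpha)]$.
\end{theorem}

\begin{proof}
Let $X$ be the coarse space, let $G=\GL_{\dim\X}$, and let $P$ be the frame bundle of $T\X$. Stabilisers act faithfully on tangent spaces, so $P$ is a smooth variety, affine over $X$. The group $G$ acts properly, and $\X=[P/G]$. We equip $P$ with the product of a volume form on $\X$ and the bi-invariant volume form of $G$.

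\emph{Step 1: twisted arcs.} Put $s^r=t$. Let $\rho$ range over diagonal representatives of the conjugacy classes of homomorphisms $\mu_r\to G$, and extend $\rho$ to a cocharacter $\lambda$. Let $P^\rho$ and $G^\rho$ be the $\A^1$-schemes of maps $x(s)\in P$ and $g(s)\in G$ satisfying
\[ x(\zeta s)=\rho(\zeta)x(s),\qquad g(\zeta s)=\rho(\zeta)g(s)\rho(\zeta)^{-1}\qquad(\zeta\in\mu_r). \]
They are fixed loci in Weil restrictions, hence smooth \cite{Edi}, and $G^\rho$ acts on $P^\rho$. Over $t\neq0$, the maps $x\mapsto\lambda(s)^{-1}x$ and $g\mapsto\lambda(s)^{-1}g\lambda(s)$ identify them with $P\times\Gm$ and $G\times\Gm$. These maps preserve the volume forms.

Let $H_\rho$ be the centraliser of $\rho$, a product of general linear groups. The components of $I\X$ are the stacks $Y=[Q/H_\rho]$, where $Q$ is a component of the fixed locus of some $\rho$ on $P$. Let $c_j\in[0,r)$ be the weights of $\mu_r$ on $TP$ along $Q$. In linearising coordinates the points of $P^\rho$ have the form $x_j=s^{c_j}y_j$. So the part of $P^\rho_0$ over $Q$ is an iterated affine bundle of rank $\#\{j:c_j\ne0\}$, and the volume form has order $\sum c_j/r$ along it.

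The value of $\partial\alpha$ on a loop $\ell$ in $P_0^\rho$ is the value of $\alpha$ on the torus swept out by small circles $|t|=\varepsilon$ around $\ell$. The map to $\X$ extends to $P^\rho\times_{\A^1}[\A^1_s/\mu_r]$. There, letting $\varepsilon$ tend to zero deforms this torus into $\ell\times S^1\to P^\rho_0\times B\mu_r$. Hence $\partial\alpha$ is the pullback of $\pm\tau(\alpha)$, with a universal sign. We orient the circle so that the sign is negative.

The weights on $TP$ are those on $T\X$ together with those on $\operatorname{Lie}G$. Moreover, $[Q,\xi]=[H_\rho][Y,\xi]$ for any class $\xi$ on $Y$, since $Q\to Y$ is an iterated complement of subbundles in vector bundles. Making the same computation for $G^\rho$ and dividing, we obtain
\begin{equation}\label{eq:sectors}
\sum_\rho\frac{\vol(P^\rho)}{\vol(G^\rho)}=\sum_Y\LL^{\operatorname{codim}Y-F(Y)}[Y,-\tau(\alpha)]=[h_\st(\X,\alpha)].
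\end{equation}
Here $\vol(G^\rho)$ is a power of $\LL$ times $[H_\rho]$, so it is invertible in the completion. The last equality uses the involution $\gamma\mapsto\gamma^{-1}$ of $I\X$.

\emph{Step 2: lifting charts.} Partition $\mathcal S_m$ into charts $\V$ mapping to $X$, and put $\V[s]=\V\times_{\A^1}\A^1_s$. The map from $\{s\neq0\}$ to $V$ extends to $\V[s]\to\X$. Indeed, \'etale locally on $X$ we have $\X=[W/\Gamma]$ with $|\Gamma|$ dividing $r$. The induced $\Gamma$-torsor extends over $\V[s]$ by Abhyankar's lemma, and its map to $W$ extends because $W\to X$ is finite. The extensions are unique, so they glue and are $\mu_r$-invariant.

The pullback of $T\X$ has a frame of $\mu_r$-eigenvectors near each point of $\V_0$. After refining the partition, each chart therefore has a lift $\sigma\colon\V\to P^\rho$ for some $\rho$. The map
\[ \V\times_{\A^1}G^\rho\to P^\rho,\qquad(v,g)\mapsto g\sigma(v), \]
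is an open immersion over $t\ne0$. It defines a chart of $P$ of volume $\vol(\V)\vol(G^\rho)$.

This chart contains every arc $x$ of any $P^{\rho'}$ which lies over an arc $v$ of $\V$. To see this, write $x=g\sigma(v)$ with a unique $g\in G(\kappa((s)))$. As the action is proper, $g\in G(\kappa[[s]])$. Uniqueness gives $g(\zeta s)=\rho'(\zeta)g(s)\rho(\zeta)^{-1}$. Setting $s=0$ shows that $\rho'=\rho$, so $g$ is an arc of $G^\rho$.

\emph{Step 3: the limit.} By Step 2, $\vol(\mathcal S_m)=\sum_\rho\vol(C_m^\rho)/\vol(G^\rho)$, where $C^\rho_m$ is the cylinder of arcs of $P^\rho$ lying over $\mathcal S_m$. These cylinders exhaust the arcs which generically lie over $V$. We conclude by (M1), (M2), \eqref{eq:estimate} and \eqref{eq:sectors}.
\end{proof}

\section{A nilpotence theorem for relative correspondences}

\subsection{$\delta$-regular morphisms}
The following is an infinitesimal version of Ng\^o's $\delta$-regularity \cite{Ngo}.

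\begin{definition}\label{def:delta}
Let $Y$ be a smooth connected stack, proper over $B$. We call $Y$ \emph{$\delta$-regular} if the following holds for every scheme point $z$ in the image of $Y$, with closure $Z$. After replacing $B$ by an open neighbourhood of $z$, there are commuting vector fields $v_1,\dots,v_k$ on $Y$ such that
\begin{itemize}
\item[(a)] they annihilate the functions pulled back from $B$;
\item[(b)] they are linearly independent at every point over $Z$;
\item[(c)] $k\ge2\dim Y_z+\dim Z-\dim Y$.
\end{itemize}
Let $\CHM^\delta(B)$ be the category of summands of finite sums of motives $h(Y)\otimes\LL^a$ with $Y$ $\delta$-regular.
\end{definition}

\begin{lemma}\label{lem:lagrangian}
If $\X\to B$ is a Lagrangian fibration, then $h_\st(\X,\alpha)$ lies in $\CHM^\delta(B)$.
\end{lemma}

\begin{proof}
Let $Y$ be a connected finite \'etale cover of a component of $I\X$. It suffices to show that $Y$ is $\delta$-regular. The map $Y\to\X$ is unramified, and the pullback of the symplectic form is nondegenerate. The fibres of $Y\to B$ are isotropic, so $2\dim Y_z\le\dim Y$.

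Put $k=\dim Z$, and choose functions $t_1,\dots,t_k$ on $B$ near $z$ which restrict to \'etale coordinates on $Z$. Stratify the preimage of $Z$ in $\X$ by smooth substacks, and shrink $B$ until every stratum is smooth over $Z$. Then the $dt_j$ are linearly independent at every point of $\X$ over $Z$, and so are the Hamiltonian vector fields $v_j$ of the $t_j$. Functions from $B$ Poisson commute. Hence the $v_j$ commute and satisfy (a). Vector fields on $\X$ lift canonically to $I\X$, and then to $Y$.
\end{proof}

\subsection{Invariant cycles}
Given vector fields on a stack, we call a closed substack \emph{invariant} if they preserve its ideal, and a cycle invariant if its components are. In characteristic zero the reduction, the irreducible components and the singular locus of an invariant substack are invariant. Vector fields descend to coarse spaces and lift to functorial resolutions \cite[Corollary 4.7]{GKK}.

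\begin{lemma}\label{lem:invariant}
Let $W$ be a proper stack over an algebraically closed field of characteristic zero, equipped with commuting vector fields. Let $E$ be a vector bundle to which they lift as commuting linear vector fields. For every invariant closed substack $D\subset E$, the class $0_E^![D]$ is algebraically equivalent to an invariant cycle on $W$ with rational coefficients.
\end{lemma}

\begin{proof}
The class is the pushforward from $\mathbb P(E\oplus\mathcal O)$ of $c_{\mathrm{top}}(Q)\cap[\overline D]$, where $Q$ is the universal quotient bundle. Equivariant proper pushforward and flat pullback preserve invariant cycles. Passing to the flag bundle of $Q$, we reduce to classes $c_1(L)\cap[\Gamma]$, where $\Gamma$ is integral and invariant and $L$ is an equivariant line bundle. A power of $L$ descends to the coarse space of $\Gamma$. After resolving this space we may assume that $\Gamma$ is a smooth projective variety.

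Let $\widetilde G$ be the smallest algebraic subgroup of $\operatorname{Aut}(\Gamma,L)$ which contains the scalars and whose Lie algebra contains the given vector fields. It is connected and commutative, and $G=\widetilde G/\Gm$ acts faithfully on $\Gamma$. By the theorem of Nishi--Matsumura (see \cite{Bri}), the kernel $H$ of $G\to\Alb(\Gamma)$ is affine. Commutative extensions of $H$ by $\Gm$ split. So the extension $\widetilde G$ comes from the abelian variety $G/H$, and hence from an element $\xi\in\Pic^0(\Alb\Gamma)$. It follows that $L'=L\otimes\xi^{-1}$ is $G$-linearised.

Stabilisers of points of $\Gamma$ lie in $H$, which is the product of a diagonalisable group and a unipotent group. The diagonalisable factor acts faithfully, hence generically freely. A general stabiliser is therefore unipotent, and acts trivially on the fibre of $L'$. Thus $\Gm$ acts generically freely on the rational quotient by $G$ of the total space of $L'$. By Hilbert's Theorem 90, $L'$ has a nonzero $G$-invariant rational section. Its divisor is invariant, and algebraically equivalent to $c_1(L)$.
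\end{proof}

\subsection{Nilpotence}
A Chow motive over an algebraically closed field is of \emph{abelian type} if it is a summand of a sum of Tate twists of motives of abelian varieties. We use two theorems.
\begin{itemize}
\item[(N1)] An endomorphism of a Chow motive which is algebraically equivalent to zero is nilpotent (Voevodsky \cite{Voe}, and independently Voisin).
\item[(N2)] A homologically trivial endomorphism of a motive of abelian type is nilpotent (Kimura \cite{Kim}).
\end{itemize}

\begin{proposition}\label{prop:factor}
Let $M=\bigoplus_jh(Y_j)\otimes\LL^{a_j}$ with all $Y_j$ $\delta$-regular. Suppose that $x\in\End(M)$ vanishes outside a closed subset $Z\subset B$, and let $z$ be a generic point of $Z$. After shrinking $B$ around $z$, the morphism $x$ factors as
\[ M\xrightarrow{\ u\ }H\xrightarrow{\ y\ }H'\xrightarrow{\ w\ }M, \]
where $H$ and $H'$ are sums of Tate twists of motives of smooth proper families over $Z$. Moreover, over the geometric point $\bar z$, the morphism $c=uw\colon H'\to H$ is algebraically equivalent to one which factors through a motive of abelian type.
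\end{proposition}

\begin{proof}
Shrink $B$ so that $Z$ is smooth and irreducible, and so that the vector fields of Definition \ref{def:delta} exist on each $Y_j$. Put $Y=\bigsqcup Y_j$. Let $f\colon F\to Y$ be the disjoint union of the functorial resolutions of the irreducible components of $Y\times_BZ$. After shrinking again, $F$ is smooth over $Z$. The vector fields lift to $F$.

The cycle $x$ is supported over $Z$, and proper surjections are surjective on rational Chow groups. So $x=(f\times f)_*y$ for a cycle $y$ on $F\times_ZF$. This says that $x=wyu$ with $u=f^*$ and $w=f_*$, where $H$ and $H'$ are the appropriate sums of twisted motives of the components of $F$.

The correspondence $c=f^*f_*$ is the refined pullback of the diagonal of $Y$ to $F\times F$. It vanishes on pairs of components lying over different $Y_j$. Let $F',F''$ be components over the same $Y_j$, and put $W=F'\times_{Y_j}F''$. The corresponding part of $c$ is the image of $0_E^![D]$. Here $E=TY_j|_W$, and $D\subset E$ is the normal cone of $W\to F'\times F''$. The diagonal vector fields act compatibly on $F'\times F''$, on $Y_j\times Y_j$ and on $Y_j$. Hence they act on $W$ and $E$, and preserve $D$. By condition (a) they restrict to the fibres over $\bar z$.

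Lemma \ref{lem:invariant} shows that over $\bar z$ the class $0^!_E[D]$ is algebraically equivalent to a combination of invariant integral substacks $\Gamma\subset W_{\bar z}$. Their dimension is
\[ \dim F'+\dim F''-\dim Y_j-\dim Z\ \le\ 2\dim Y_{j,z}+\dim Z-\dim Y_j\ \le\ k. \]
By condition (b), the $k$ vector fields are independent at every point of $W_{\bar z}$. So every nonempty invariant closed substack has dimension at least $k$. It follows that $\dim\Gamma=k$, that the singular locus of $\Gamma$ is empty, and that the vector fields trivialise $T\Gamma$.

The stabilisers of $\Gamma$ then act trivially on its tangent spaces. Thus $\Gamma$ is a gerbe over a smooth projective variety with trivial tangent bundle, which is an abelian variety. The correspondence defined by $\Gamma\to F'_{\bar z}\times F''_{\bar z}$ factors through a Tate twist of $h(\Gamma)$, and this motive is of abelian type.
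\end{proof}

\begin{theorem}\label{thm:nil}
Let $x$ be an endomorphism of an object of $\CHM^\delta(B)$. If $x$ acts by zero on all stalks of the realisation, then $x$ is nilpotent.
\end{theorem}

\begin{proof}
Extending $x$ by zero, we may assume that the object is as in Proposition \ref{prop:factor}. Let $Z$ be a minimal closed subset outside which a power of $x$ vanishes, and replace $x$ by this power. Suppose that $Z$ is nonempty. Let $z$ be a generic point of $Z$, and factor $x=wyu$ near $z$. For every $m\geq1$ we have
\[ (cy)^{m+1}=u\,x^m\,wy,\qquad x^{m+1}=wy\,(cy)^m\,u. \]
By the first identity, $(cy)^2$ acts by zero on the cohomology of the closed fibres of $H$. By smooth base change the same holds over $\bar z$.

Over $\bar z$, the morphism $c$ is algebraically equivalent to a composite $H'\xrightarrow{q}M'\xrightarrow{p}H$ with $M'$ of abelian type. Since $pqy$ is nilpotent on cohomology, so is $qyp\in\End(M')$. By (N2), $qyp$ is nilpotent, and hence so is $pqy$. A power of $cy$ is therefore algebraically trivial, and $cy$ is nilpotent over $\bar z$ by (N1).

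Rational Chow groups inject under field extensions. So a power of $cy$ vanishes over $z$, and hence over an open subset of $Z$. By the second identity, a power $x^m$ vanishes over an open neighbourhood $U$ of $z$ in $B$. A composite of correspondences supported over two closed subsets is supported over their intersection. Thus $x^{m+1}$ vanishes outside $Z\setminus U$, contradicting the minimality of $Z$.
\end{proof}

\begin{corollary}\label{cor:lift}
Two objects of $\CHM^\delta(B)$ which are isomorphic as homological motives are isomorphic as Chow motives. In that case, every morphism between them whose realisation is invertible is an isomorphism.
\end{corollary}

\begin{proof}
Choose correspondences $f$ and $g$ with mutually inverse realisations. By Theorem \ref{thm:nil}, $gf-1$ and $fg-1$ are nilpotent, so $f$ is invertible. For the second claim it now suffices to treat an endomorphism $x$. The minimal polynomial $P$ of its realisation has nonzero constant term, and $P(x)$ is nilpotent. So $x$ is invertible.
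\end{proof}

\section{Mirror symmetry}

\subsection{The setting}
By Example \ref{ex:arith}(a) and Lemma \ref{lem:lagrangian}, the following result contains Theorem \ref{thm:main}. By Example \ref{ex:arith}(b), it also applies to the dual pairs of \cite[Theorem 6.11]{GWZ1}. The equality of stringy $E$-polynomials follows by taking compactly supported cohomology.

\begin{theorem}\label{thm:mirror}
Let $(\X_1,\alpha_1)$ and $(\X_2,\alpha_2)$ be arithmetically dual Calabi--Yau orbifolds over $B$. Their stringy motives are isomorphic as homological motives over $B$. If both lie in $\CHM^\delta(B)$, they are isomorphic as Chow motives over $B$.
\end{theorem}

We fix $\phi$ and $S$ as in Definition \ref{def:arith}. We may assume that $S$ is smooth, and that $V_i=\X_i\times_BS$ is a torsor under an abelian scheme. The isogeny $\phi$ identifies the top-degree forms on $T_1$ and $T_2$. Wedging with rational top-degree forms on $B$, it identifies the generic fibres of the two line bundles on $B$ which pull back to the canonical bundles. The next lemma replaces the codimension hypothesis of \cite{GWZ1}.

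\begin{lemma}\label{lem:forms}
This identification extends to an isomorphism of line bundles on $B$.
\end{lemma}

\begin{proof}
The question is local on $B$, so choose nowhere vanishing top-degree forms $\omega_i$ on $\X_i$. Then $\omega_1$ corresponds to $f\omega_2$ for some $f\in K^\times$. Integrating along the fibres over $S(\C)$, we find for every compact $\Omega\subset B(\C)$ that
\[ \int_{V_1(\C)|_\Omega}|\omega_1|^2=\deg\phi\cdot\int_{V_2(\C)|_\Omega}|f\omega_2|^2. \]
The left side is finite by properness. A locally square integrable rational top-degree form on an orbifold is regular. So $f$ is regular on $\X_2$, and hence on the normal variety $B$. By symmetry $1/f$ is regular.
\end{proof}

\subsection{Comparison of the fibres}

\begin{lemma}\label{lem:torsor}
Let $G$ be a commutative algebraic group over a field $\kappa\supset\C$, let $T$ be a $G$-torsor, and let $\xi\in H^1(T,\Z/N)$. In $\DM_c(\kappa)$ we have
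\[ h(T,\xi)\simeq\mathbf V\otimes h(G^\circ,0), \]
where $\mathbf V$ is the Artin motive of the Galois representation $H^0(T_{\bar\kappa},\Lambda_\xi)$. The motive $h(G^\circ,0)$ depends only on the isogeny class of $G^\circ$.
\end{lemma}

\begin{proof}
Isogenies of connected commutative groups induce isomorphisms of motives \cite{AEH}. By duality the same holds with compact supports.

Let $T'$ be a component of $T$. It is a $G^\circ$-torsor over a finite extension $\kappa'$ of $\kappa$. If $x_1,\dots,x_m$ is a Galois orbit of points of $T'$ over $\kappa'$, then $x\mapsto\sum(x-x_j)$ is a morphism $T'\to G^\circ_{\kappa'}$. Geometrically it is an isogeny, so it induces an isomorphism of motives.

If $\xi$ is geometrically trivial on $T'$, it comes from $\kappa'$, and the projection formula gives the claimed contribution. Otherwise $\Lambda_\xi$ is, over $\bar\kappa$, a nontrivial isotypic part of the pushforward of $\Lambda$ along an isogeny. Its motive is then zero, and so is its space of sections.
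\end{proof}

For a chart $\B$ of $S$, let $V_i|_\B$ be the set of points of $V_i$ lying over arcs of $\B$. By properness these are the arcs of $\B\times_BX_i$, where $X_i$ is the coarse space. So $V_i|_\B$ is bounded.

\begin{proposition}\label{prop:generic}
Let $\B$ be a chart of $S$. After replacing $\B$ by an open neighbourhood of the generic point $\eta$ of $\B_0$, we have $\vol(V_1|_\B)=\vol(V_2|_\B)$.
\end{proposition}

\begin{proof}
\emph{Step 1: N\'eron models.} The local ring at $\eta$ is a discrete valuation ring with uniformiser $t$. Let $\kappa$ be its residue field. Let $\N_i$ and $\T_i$ be the N\'eron models of $A_i$ and $T_i$ over this ring. Either $\T_i$ has empty special fibre, or it is an $\N_i$-torsor \cite[\S6.5]{BLR}. As $\kappa$ has characteristic zero, $\phi$ extends to an \'etale map $\N_1\to\N_2$, which is an isogeny on the identity components of the special fibres \cite[\S7.3]{BLR}. We shrink $\B$ so that all of this is defined over $\B$.

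Choose a resolution $\mathcal Y_i$ of the main component of $\B\times_BX_i$ which is an isomorphism over $t\ne0$. Let $\mathcal U_i$ be its smooth locus over $\A^1$. After shrinking $\B$, the scheme $\mathcal U_i$ is smooth over $\B$, and the N\'eron mapping property provides a morphism $\mathcal U_i\to\T_i$. Every point of $V_i|_\B$ is an arc of $\mathcal U_i$, hence of $\T_i$. So the components of $\T_{i,0}$ define a partition of $V_i|_\B$ into charts.

By Lemma \ref{lem:forms}, the canonical bundles have local generators of the form $\phi^*\nu\wedge\omega_S$ and $\nu\wedge\omega_S$. Here $\nu$ is translation invariant, and $\omega_S$ is a rational form on $S$. Since $\phi$ is \'etale on the N\'eron models, these generators have one and the same order $a$ along all components of $\T_{1,0}$ and $\T_{2,0}$. Thus
\[ \vol(V_i|_\B)=\LL^{-a}[\T_{i,0},\partial\alpha_i]. \]
Isomorphisms of motives over $\kappa$ spread out. By Lemma \ref{lem:torsor}, it therefore suffices to show that the Galois representations $\mathbf V_i=H^0(\T_{i,\bar\kappa},\Lambda_{\partial\alpha_i})$ are isomorphic.

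\emph{Step 2: finite fields.} Spread out the data of Step 1 over a finitely generated ring $R\subset\C$ containing that of Definition \ref{def:arith}. We may assume that the $\mathbf V_i$ are lisse with finite monodromy on the model of $\B_0$, and that the $\ell$-adic form of Lemma \ref{lem:torsor} holds on all its fibres.

Let $z$ be a closed point of this model, with residue field $k$ of order $q$. Choose an arc $b\in\B(k[[t]])$ through $z$, and put $F=k((t))$. As in Step 1, every $F$-point of the fibre $T_{i,b}$ extends to $\mathcal Y_i$, lands in $\mathcal U_i$, and so extends to $\T_i$. The Hasse invariant of $\alpha_i$ at such a point is the value of $\partial\alpha_i$ on the Frobenius of its reduction.

Let $\nu$ now generate the invariant top-degree forms on $\N_2$, and put $g=\dim A_i$. Hensel's lemma and the trace formula give
\[ \int_{T_{i,b}(F)}f_{\alpha_i}|\nu_i|=q^{-g}\operatorname{Tr}(\mathrm{Fr}_z,\mathbf V_i)\cdot\#\N^\circ_{i,z}(k),\qquad\nu_1=\phi^*\nu,\quad\nu_2=\nu. \]
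The two integrals agree by arithmetic duality. The groups $\N^\circ_{i,z}$ are isogenous, so they have the same nonzero number of points. Hence $\mathbf V_1$ and $\mathbf V_2$ have the same Frobenius traces. By Chebotarev's theorem they are isomorphic.
\end{proof}

\subsection{Proof of Motivic Mirror Symmetry}

\begin{proposition}\label{prop:fubini}
For every chart $\B$ of $S$ we have $\vol(V_1|_\B)=\vol(V_2|_\B)$.
\end{proposition}

\begin{proof}
Call a chart \emph{good} if the equality holds for it. By Proposition \ref{prop:generic} and \S\ref{sec:charts}, every chart has a partition into a good chart and finitely many charts with Jacobian order at least one. Repeating this $m$ times, we partition $\B$ into good charts and charts $g\colon\B'\to\B$ with $\jac(g)\ge m$. We bound the contribution of the latter.

Fix a partition of $V_i|_\B$ into charts $p\colon\V\to\B$, independently of $m$. As $p$ is smooth over $t\neq0$, there is a constant $c$ such that $t^c$ kills the cokernel of the wedge product
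\[ p^*\Omega^{\mathrm{top}}_{\B/\A^1}\otimes\Omega^{\dim A_i}_{\V/\A^1}\to\Omega^{\mathrm{top}}_{\V/\A^1}. \]
Partition $V_i|_{\B'}$ into charts $\V'$ which map both to $\B'$ and to one of the $\V$. Top-degree forms on $\B$ become divisible by $t^m$ on $\B'$. So the Jacobian of $\V'\to\V$ has order at least $m-c$, and $a(\V')\ge a(\V)+m-c$.

By \eqref{eq:estimate}, the difference $\vol(V_1|_\B)-\vol(V_2|_\B)$ lies in $\KK_{\le c'-2m}$, with $c'$ independent of $m$. Since $m$ is arbitrary, it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mirror}]
Let $I$ be the ideal of $B\setminus S$. For $m\geq1$, consider the points of $S$ along which $I$ has order at most $m$. They form a bounded set: they are the arcs of the open part of the blow-up of $B\times\A^1$ along $(I,t^m)$ on which $I$ generates the exceptional ideal.

The preimages of these sets in $V_i$ are bounded and exhaust the points of $V_i$. By Proposition \ref{prop:fubini}, their volumes do not depend on $i$. Theorem \ref{thm:orbifold} gives
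\[ [h_\st(\X_1,\alpha_1)]=[h_\st(\X_2,\alpha_2)] \]
in the completion of $\KK(B)$, hence in $\KK(B)$. The Krull--Schmidt property yields the first assertion, and Corollary \ref{cor:lift} the second.
\end{proof}

\section{The mirror symmetry of Hausel--Thaddeus}

\begin{proof}[Proof of Theorem \ref{thm:higgs}]
The spaces $\X_1=\M^L_{\SL_n}$ and $\X_2=\M^e_{\PGL_n}$ are Lagrangian fibrations over $\mathcal A$. The first is a variety, so its stringy motive is $h(\X_1)$ for every gerbe. Put $\alpha_2=\alpha_L$.

We use \cite[Propositions 3.2 and 3.6]{HT}, in the algebraic form of \cite[Theorem 7.18]{GWZ1}. The generic fibres $T_1,T_2$ are torsors under dual abelian varieties, and there is a class $\alpha_1\in\Br(\X_1)[n]$ with the following property. The torsor $T_2$ is a component of the moduli space of $\alpha_1$-twisted line bundles on $T_1$, and the same holds with the indices exchanged.

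The first statement provides a universal line bundle on $T_1\times T_2$, twisted by $\alpha_1+\alpha'$ for some $\alpha'\in\Br(T_2)$. So $(T_1,-\alpha_1)$ and $(T_2,\alpha')$ are dual. This line bundle exhibits $T_1$ as a component of the moduli space of $\alpha'$-twisted line bundles on $T_2$. By the second statement, $\alpha'$ and $\pm\alpha_2$ have the same image in $H^1(K,\Pic T_{2,\overline K})$, where the sign depends on the convention for biduality. Hence $\alpha'=\pm\alpha_2+\beta$ with $\beta\in\Br(K)$.

We claim that $\beta=0$. Let $\mathcal O$ be the strict henselisation of $\mathcal A$ at a point of codimension one. The spectral curve over this point is reduced. So regular Higgs bundles, at which the Hitchin map is smooth, are dense in both fibres \cite[Proposition 4.16.1]{Ngo}. We obtain sections $x_i\in\X_i(\mathcal O)$. As $\Br(\mathcal O)=0$, we have $\alpha_i(x_i)=0$. The universal line bundle gives $\alpha_1(x_1)+\alpha'(x_2)=0$ over the fraction field of $\mathcal O$, so $\beta$ vanishes there. By purity, $\beta$ lies in the Brauer group of the affine space $\mathcal A$, which is zero.

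Thus $(\X_1,\mp\alpha_1)$ and $(\X_2,\alpha_2)$ have dual generic fibres, and Theorem \ref{thm:main}(b) applies.
\end{proof}

\begin{rmk}
By Corollary \ref{cor:lift}, any morphism of motives between the two sides of Theorem \ref{thm:higgs} which realises to an isomorphism of sheaves is itself an isomorphism. So every algebraic lift of the endoscopic decomposition of \cite{MS}, which matches the characters of $\Pic^0(C)[n]$ with the twisted sectors, is an isomorphism of Chow motives over $\mathcal A$.
\end{rmk}

Finally, Theorem \ref{thm:mirror} and Example \ref{ex:arith}(c) give a general form of independence of the degree.

\begin{corollary}
Let $X_1,X_2\to B$ be Lagrangian fibrations of smooth varieties. Assume that their generic fibres are torsors under the same abelian variety $A$, and generate the same subgroup of $H^1(K,A)$. Then $h(X_1)\simeq h(X_2)$ as Chow motives over $B$ with rational coefficients.
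\end{corollary}

For $\GL_n$-Higgs bundles of degrees prime to $n$ the hypothesis holds, because the generic spectral curve has a divisor of degree $n$. In this case one recovers the independence of the degree proved in \cite{MSY}.

\begin{thebibliography}{GWZ3}

\bibitem[AEH]{AEH} G. Ancona, S. Enright-Ward, A. Huber, \emph{On the motive of a commutative algebraic group}, Doc. Math. 20 (2015).

\bibitem[Ang]{Ang} P. Angelinos, \emph{$p$-adic integration for derived equivalent abstract Hitchin systems}, Ph.D. thesis, University of Toronto, 2023.

\bibitem[Bon]{Bon} M. Bondarko, \emph{Weights for relative motives: relation with mixed complexes of sheaves}, Int. Math. Res. Not. (2014).

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[Bri]{Bri} M. Brion, \emph{Some basic results on actions of nonaffine algebraic groups}, in Symmetry and Spaces, Progr. Math. 278, 2010.

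\bibitem[CNS]{CNS} A. Chambert-Loir, J. Nicaise, J. Sebag, \emph{Motivic integration}, Progr. Math. 325, 2018.

\bibitem[CD]{CD} D.-C. Cisinski, F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[CH]{CH} A. Corti, M. Hanamura, \emph{Motivic decomposition and intersection Chow groups I}, Duke Math. J. 103 (2000).

\bibitem[dCM]{dCM} M. A. de Cataldo, L. Migliorini, \emph{The Chow motive of semismall resolutions}, Math. Res. Lett. 11 (2004).

\bibitem[DL]{DL} J. Denef, F. Loeser, \emph{Motivic integration, quotient singularities and the McKay correspondence}, Compositio Math. 131 (2002).

\bibitem[Edi]{Edi} B. Edixhoven, \emph{N\'eron models and tame ramification}, Compositio Math. 81 (1992).

\bibitem[GKK]{GKK} D. Greb, S. Kebekus, S. Kov\'acs, \emph{Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties}, Compos. Math. 146 (2010).

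\bibitem[GS]{GS} M. Groechenig, S. Shen, \emph{Complex $K$-theory of moduli spaces of Higgs bundles}, preprint, 2022.

\bibitem[GSu]{GSu} M. Groechenig, E. Sundbo, \emph{Gerbe-corrected stringy $E$-functions}, arXiv:2611.33418.

\bibitem[GWZ1]{GWZ1} M. Groechenig, D. Wyss, P. Ziegler, \emph{Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration}, Invent. Math. 221 (2020), 505--596.

\bibitem[GWZ2]{GWZ2} M. Groechenig, D. Wyss, P. Ziegler, \emph{Geometric stabilisation via $p$-adic integration}, J. Amer. Math. Soc. 33 (2020).

\bibitem[GWZ3]{GWZ3} M. Groechenig, D. Wyss, P. Ziegler, \emph{Twisted points of quotient stacks, integration and BPS-invariants}, arXiv:2409.17358.

\bibitem[HT]{HT} T. Hausel, M. Thaddeus, \emph{Mirror symmetry, Langlands duality, and the Hitchin system}, Invent. Math. 153 (2003), 197--229.

\bibitem[HPL]{HPL} V. Hoskins, S. Pepin Lehalleur, \emph{Motivic mirror symmetry and $\chi$-independence for Higgs bundles in arbitrary characteristic}, arXiv:2205.15393.

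\bibitem[Jin]{Jin} F. Jin, \emph{Borel--Moore motivic homology and weight structure on mixed motives}, Math. Z. 283 (2016).

\bibitem[Kim]{Kim} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. 331 (2005).

\bibitem[LW]{LW} F. Loeser, D. Wyss, \emph{Motivic integration on the Hitchin fibration}, Algebr. Geom. 8 (2021).

\bibitem[Mat]{Mat} D. Matsushita, \emph{Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. 7 (2000).

\bibitem[MS]{MS} D. Maulik, J. Shen, \emph{Endoscopic decompositions and the Hausel--Thaddeus conjecture}, Forum Math. Pi 9 (2021).

\bibitem[MSY]{MSY} D. Maulik, J. Shen, Q. Yin, \emph{Algebraic cycles and Hitchin systems}, preprint, 2024.

\bibitem[Mil]{Mil} J. S. Milne, \emph{Arithmetic duality theorems}, second edition, 2006.

\bibitem[Ng\^o]{Ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).

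\bibitem[Vis]{Vis} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989).

\bibitem[Voe]{Voe} V. Voevodsky, \emph{A nilpotence theorem for cycles algebraically equivalent to zero}, Int. Math. Res. Not. (1995).

\bibitem[Wang]{Wang} C.-L. Wang, \emph{$K$-equivalence in birational geometry}, preprint, 2002.

\bibitem[Yas]{Yas} T. Yasuda, \emph{Twisted jets, motivic measures and orbifold cohomology}, Compos. Math. 140 (2004).

\end{thebibliography}

\end{document}
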